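\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CDach}{\widehat{\mathbb{C}}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\IMG}{\operatorname{IMG}}

\begin{document}

\title[Finite certificates for rational maps]{Finite certificates for postcritically-finite rational maps and their applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
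\keywords{Thurston maps, positive characterization, combinatorial classification problem, wreath recursions, iterated monodromy groups.}
\subjclass[2020]{Primary 37F20, 37F10; Secondary 20E08}

\begin{abstract}
A postcritically-finite branched covering of the $2$-sphere is described by a finite table of words, its wreath recursion. We prove that such a covering with hyperbolic orbifold is equivalent to a rational map if and only if its recursion passes a finite test: for some $n$ and $L$, the lengths of the level-$n$ sections of every word of length at most $L$ form a vector of Euclidean norm less than $L$. This positive characterization of rational maps puts no restriction on the critical orbits, and it includes the maps whose Julia set is the whole sphere. A second finite inequality bounds the substitutions needed to relate two recursions of the same map. Together, the two results classify all postcritically-finite rational maps with hyperbolic orbifold by finite combinatorial data.
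\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A \emph{Thurston map} is an orientation-preserving branched covering $f\colon S^2\to S^2$ of degree $d\geq2$ whose \emph{postcritical set} $P$, the union of the forward orbits of the critical values, is finite. Rational Thurston maps are called \emph{postcritically-finite}. The \emph{combinatorial classification problem} asks for a description of these rational maps by finite data. Following \cite[\S1.2]{Hlu}, one has to attach a finite model to each map, to say which models occur, and to say when two models belong to the same map.

This has been done for polynomials \cite{Poirier}, for Newton maps \cite{LMS}, and for critically fixed rational maps \cite{CGNPP,Hlu}. In each case the model is an invariant graph whose construction is special to the family. In this article, we consider all Thurston maps with \emph{hyperbolic orbifold}. The only rational Thurston maps left out are the power maps, the Chebyshev maps, and the Latt\`es maps, whose classification is classical \cite{DH}. Our models are wreath recursions, which we now recall.

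\subsection{Certificates}
Let $P=\{p_1,\dots,p_k\}$, and let $\nu_i\in\{2,3,\dots,\infty\}$ be the orbifold weight of $p_i$. The fundamental group of the orbifold of $f$ is
\[
G=\langle s_1,\dots,s_k \mid s_1\cdots s_k=1,\ s_i^{\nu_i}=1 \text{ if }\nu_i<\infty\rangle .
\]
We write $|g|$ for the word length of $g\in G$. Join the base point to its $d$ preimages, and label these by $X=\{1,\dots,d\}$. Lifting a loop $g$ under $f$ produces a permutation $x\mapsto x^g$ of $X$ and $d$ new loops $g_x\in G$, the \emph{sections} of $g$. The table of these data for $g=s_1,\dots,s_k$ is a \emph{recursion} of $f$. It determines the sections $g_v$, $v\in X^n$, that arise by lifting under $f^n$; see Section~\ref{sec:recursions}. We set
\[
\|g\|_n:=\Big(\sum_{v\in X^n}|g_v|^2\Big)^{1/2}.
\]

\begin{definition*}
A \emph{certificate} for a recursion is a pair $(n,L)\in\N^2$ such that $\|g\|_n<L$ for all $g\in G$ with $|g|\leq L$.
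\end{definition*}

Checking a certificate is a finite computation with words. The following is our main result.

\begin{theorem}\label{thm:main}
Let $f$ be a Thurston map with hyperbolic orbifold, and fix any recursion of $f$. Then $f$ is equivalent to a rational map if and only if this recursion has a certificate.
\end{theorem}

W.~Thurston's theorem \cite{DH} characterizes rational maps negatively: infinitely many multicurves must fail to be obstructions. D.~Thurston \cite{Thu} found a positive characterization, in terms of elastic graphs, for maps in which every cycle in $P$ contains a critical point. His certificate is a map between graphs that strictly decreases an energy. Such an inequality is tied to the Julia set having conformal dimension less than $2$; see \cite{PilThu}. When the Julia set is the whole sphere, the conformal dimension equals $2$. Here rational maps are characterized by the attainment of this dimension \cite{HP}, a condition that involves all scales. To our knowledge, Theorem~\ref{thm:main} is the first positive combinatorial criterion that covers these maps.

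The norms $\|g\|_n$ and their $\ell^p$-versions were studied by Matte Bon, Nekrashevych, and Zheng \cite{MNZ,Nek26}. They proved $\ell^p$-contraction for $p$ above the conformal dimension, and they observed that obstructions of Thurston type prevent contraction. Our proof of the ``if'' part of Theorem~\ref{thm:main} follows this observation. For Julia sets other than the sphere, the ``only if'' part is close to their result and to \cite{Thu}. The new point is that contraction is still \emph{strict} at the critical exponent $p=2$ when the Julia set is the whole sphere. In that case the inverse branches of $f$ together preserve area, so nothing is gained infinitesimally. The gain appears on long words, because no geodesic is stretched evenly by all inverse branches.

\subsection{Combinatorial classification problem}
The tables that occur as recursions of Thurston maps with hyperbolic orbifold are described by four elementary conditions. We call them \emph{sphere recursions}. Two such tables define equivalent maps exactly when they are related by a \emph{substitution} $s_i\mapsto t_is'_{\sigma(i)}t_i^{-1}$, whose \emph{length} is $\max_i|t_i|$. These facts are known; see Section~\ref{sec:classification}. Theorem~\ref{thm:main} says which tables belong to rational maps. It remains to reduce the infinitely many possible substitutions to a finite list.

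For this we introduce \emph{full certificates}. A full certificate of \emph{level} $n$ consists of a certificate $(n,L)$ with a prescribed margin and a finite family of paths of small energy in a planar graph determined by $f^n$. Its \emph{height} is a bound for the degree and for the word lengths involved.

\begin{theorem}\label{thm:class}
A sphere recursion has a full certificate if and only if it is a recursion of a rational map. Suppose that $\psi$ and $\psi'$ have full certificates of levels $n\geq n'$ and of heights at most $H$. Then their rational maps are conformally conjugate if and only if a substitution of length at most $H^{3n}$ carries $\psi$ to $\psi'$.

Consequently, there is a canonical bijection between the conformal conjugacy classes of postcritically-finite rational maps with hyperbolic orbifold and the classes of fully certified sphere recursions modulo these short substitutions.
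\end{theorem}

That rationality and equivalence are decidable was shown in \cite{BBY,BD2}. The algorithm in \cite{BBY} recognizes a rational map by computing it. The conditions in Theorem~\ref{thm:class} involve only words and counting.

We should say plainly what Theorem~\ref{thm:class} does not give. Its models are not canonical invariant graphs, as Hubbard trees and Tischler graphs are. We also prove no useful upper bound for the level of the smallest certificate.

\subsection{Pullbacks of closed curves}
A key step in \cite[\S6]{Hlu} is that pulling back under a critically fixed map does not increase the total complexity of a curve. A quadratic version of this holds for all the rational maps considered here. If a closed curve $\gamma$ in $S^2\setminus P$, not necessarily simple, represents $g\in G$, we set $\ell(\gamma):=\lim_{N\to\infty}|g^N|/N$. A \emph{pullback} of $\gamma$ under $f^n$ is a closed lift $\delta$ of a power of $\gamma$, followed until it first closes up. We write $\deg\delta$ for this power.

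\begin{theorem}\label{thm:curves}
A Thurston map $f$ with hyperbolic orbifold is equivalent to a rational map if and only if there are $C>0$ and $\kappa<1$ such that
\begin{equation}\label{eq:curves}
\sum_{\delta}\frac{\ell(\delta)^2}{\deg\delta}\leq C\kappa^n\,\ell(\gamma)^2
\end{equation}
for all $n\in\N$ and all closed curves $\gamma$ in $S^2\setminus P$. The sum is over the pullbacks of $\gamma$ under $f^n$.
\end{theorem}

Because of the weights $1/\deg\delta$, this does not decide the global curve attractor problem.

\subsection{Further applications and connections}
Bartholdi and Dudko \cite{BD4} showed that contraction in the $\ell^\infty$-norm characterizes the absence of Levy cycles. Theorem~\ref{thm:main} says that the $\ell^2$-norm plays the same role for all Thurston obstructions.

For a contracting self-similar group, Nekrashevych \cite{Nek26} compares the $\ell^p$-contraction coefficient $\eta_p$, defined in Section~\ref{sec:curves}, with the asymptotic $p$-modulus $\theta_p$. He proves that $\eta_p\leq\theta_p$ and that the conformal dimension of the limit space is $\inf\{p:\theta_p<1\}$. He asks for which groups $\eta_p=\theta_p$. We find that equality fails for a large natural class of iterated monodromy groups.

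\begin{cor}\label{cor:img}
Let $f$ be a postcritically-finite rational map with hyperbolic orbifold. Then the iterated monodromy group $\IMG(f)$ has $\eta_p<1$ for some $p<2$. If the Julia set of $f$ is $\CDach$, then $\eta_p<1\leq\theta_p$ for this $p$.
\end{cor}

\subsection*{Structure of the article}
Section~\ref{sec:recursions} reviews recursions and gives a geometric criterion for the existence of a certificate. Section~\ref{sec:examples} contains two examples. In Section~\ref{sec:existence} we show that rational maps have certificates. Theorems~\ref{thm:main} and~\ref{thm:curves} and Corollary~\ref{cor:img} are then proved in Section~\ref{sec:curves}, and Theorem~\ref{thm:class} in Section~\ref{sec:classification}.

\subsection*{Notation}
We write $\CDach$ for the Riemann sphere, $\D$ for the unit disc, and $\deg(f,y)$ for the local degree of $f$ at $y$. Paths are concatenated from left to right. The letter $C$ denotes constants that do not depend on the level $n$, while $C_n$ may depend on it.

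\section{Thurston maps and their recursions}\label{sec:recursions}

We refer to \cite{BM,Nek05} for background. Thurston maps $f$ and $f'$ are \emph{equivalent} if $h_0\circ f=f'\circ h_1$ for orientation-preserving homeomorphisms $h_0,h_1$ that are isotopic relative to $P$.

For $y\in S^2$, let $\nu(y)$ be the least common multiple of the numbers $\deg(f^n,z)$ with $n\geq0$ and $f^n(z)=y$. Then $\nu>1$ exactly on $P$, and $\nu=\infty$ exactly on the set $P^\infty$ of points in cycles that contain a critical point. Moreover, $\nu(y)\deg(f,y)$ divides $\nu(f(y))$. Set $\nu_i=\nu(p_i)$. The orbifold is \emph{hyperbolic} if $\sum_i(1-1/\nu_i)>2$. This fails precisely when
\begin{equation}\label{eq:parabolic}
\nu(y)\deg(f,y)=\nu(f(y))\quad\text{for all }y\in S^2;
\end{equation}
see \cite[\S2.5]{BM}. In the hyperbolic case, $G$ is a Fuchsian group of finite covolume. It is word hyperbolic, and the $s_i$ are non-trivial and pairwise non-conjugate.

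A \emph{multicurve} $\Gamma$ is a set of disjoint, pairwise non-isotopic simple closed curves in $S^2\setminus P$, each with at least two points of $P$ on either side. The linear map $f_\Gamma\colon\R^\Gamma\to\R^\Gamma$ sends $\gamma$ to $\sum[\delta]/\deg\delta$, summed over the pullbacks of $\gamma$ under $f$ that are isotopic to curves in $\Gamma$. We use the following form of W.~Thurston's theorem \cite{DH}. If the orbifold is hyperbolic and every $f_\Gamma$ has spectral radius less than $1$, then $f$ is equivalent to a rational map. Equivalent rational maps with hyperbolic orbifold are conformally conjugate.

Fix a base point $*\notin P$ and a \emph{star}, that is, arcs $e_1,\dots,e_k$ from $*$ to $p_1,\dots,p_k$ that are disjoint apart from $*$ and are labeled in cyclic order. The loop $s_i$ follows $e_i$, turns once around $p_i$, and returns. Let $*_x$, $x\in X$, be the preimages of $*$, and choose \emph{connecting paths} $\lambda_x$ from $*$ to $*_x$ in $S^2\setminus P$. If $\tilde g$ is the lift of a loop $g$ that starts at $*_x$, then $x^g$ and $g_x$ are defined by
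\[
\tilde g\text{ ends at }*_{x^g},\qquad g_x=\lambda_x\,\tilde g\,\lambda_{x^g}^{-1}.
\]
By the divisibility property of $\nu$, these operations descend from $\pi_1(S^2\setminus P,*)$ to $G$. They extend to words by $g_{xv}=(g_x)_v$ and $(xv)^g=x^gv^{g_x}$. This identifies $X^n$ with $f^{-n}(*)$ and gives a recursion of $f^n$. For all $v\in X^n$ we have
\begin{equation}\label{eq:cocycle}
(gh)_v=g_v\,h_{v^g}.
\end{equation}
Equivalent maps have the same recursions, for corresponding choices of stars and connecting paths.

The next lemma is the subadditivity argument familiar from growth estimates for self-similar groups.

\begin{lemma}\label{lem:iterate}
Suppose that $0<\theta<1$ and that $\|g\|_n\leq\theta L$ whenever $|g|\leq L$. Then
\begin{equation}\label{eq:iterate}
\|g\|_{jn}\leq\theta^j|g|+\frac{\theta}{1-\theta}\,L\,d^{jn/2}\qquad\text{for all }g\in G\text{ and }j\in\N.
\end{equation}
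In particular, if there is a certificate, then there are $C>0$ and $\kappa<1$ with
\begin{equation}\label{eq:decay}
\|g\|_m\leq C\kappa^m|g|+C_m\qquad\text{for all }g\in G\text{ and }m\in\N.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cocycle} and Minkowski's inequality, $\|gh\|_n\leq\|g\|_n+\|h\|_n$. Cutting $g$ into words of length at most $L$, we get $\|g\|_n\leq\theta|g|+\theta L$. We apply this to all sections of level $m$ and obtain
\[
\|g\|_{m+n}\leq\theta\|g\|_m+\theta Ld^{m/2}.
\]
Now \eqref{eq:iterate} follows by induction. Since $\|g\|_1\leq C|g|$, we also have $\|g\|_{m+1}\leq C\|g\|_m$, which gives \eqref{eq:decay}.
\end{proof}

Suppose that $G$ acts properly and cocompactly by isometries on a length space $(Y,D_0)$, and that continuous maps $F_x\colon Y\to Y$, $x\in X$, satisfy
\begin{equation}\label{eq:equiv}
F_x(gz)=g_xF_{x^g}(z).
\end{equation}
Define $F_v$ for words by $F_{xv}=F_v\circ F_x$. Then \eqref{eq:equiv} holds for words as well. Hence
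\[
D_n(a,b):=\Big(\sum_{v\in X^n}D_0(F_va,F_vb)^2\Big)^{1/2}
\]
is a $G$-invariant pseudometric on $Y$. Clearly,
\begin{equation}\label{eq:Dsum}
D_{m+n}(a,b)^2=\sum_{v\in X^m}D_n(F_va,F_vb)^2.
\end{equation}

\begin{lemma}\label{lem:geometric}
If $D_n\leq\theta D_0+A$ for some $n\in\N$, $\theta<1$, and $A\geq0$, then the recursion has a certificate.
\end{lemma}

\begin{proof}
By \eqref{eq:Dsum} and induction, $D_{jn}\leq\theta^jD_0+A_j$ with constants $A_j$. Fix $o\in Y$. By the \v{S}varc--Milnor lemma, there is $c\geq1$ with $c^{-1}|g|-c\leq D_0(o,go)\leq c|g|$. For $v\in X^m$, equation \eqref{eq:equiv} gives $D_0(o,g_vo)\leq D_0(F_vo,F_vgo)+C_m$. Therefore
\[
\|g\|_{jn}\leq c\,D_{jn}(o,go)+A_j'\leq c^2\theta^j|g|+A_j''.
\]
Choose $j$ with $c^2\theta^j<1$, and then $L$ large. The pair $(jn,L)$ is a certificate.
\end{proof}

\section{Two examples}\label{sec:examples}

\begin{example}[Critically fixed maps]
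Let $\sG$ be a connected planar graph without loops and with at least three vertices. Let $f$ be obtained from the identity by blowing up each edge of $\sG$, as in \cite[\S5.1]{Hlu}. Thus each edge $e$ is replaced by a disc $B_e$ that maps onto the complement of $e$, and whose two boundary arcs map onto $e$. The set $P$ is the vertex set of $\sG$, and $G$ is the fundamental group of the dual graph $\sG^*$. Give the edges of $\sG^*$ length $1$.

We define a map $f^{-1}(\sG^*)\to\sG^*$ that is homotopic to the inclusion in $S^2\setminus P$. All vertices and edges inside $B_e$ go to the midpoint of the dual edge $e^*$. The two lifts of $e^*$ that cross $\partial B_e$ go to the two halves of $e^*$. On the universal cover of $\sG^*$ this yields maps $F_x$ satisfying \eqref{eq:equiv}. Along each edge, two of them have speed $1/2$ and the others are constant. Hence $D_1\leq D_0/\sqrt2$, and there is a certificate. Theorem~\ref{thm:main} thus recovers the realization result of Pilgrim and Tan \cite{PT} used in \cite{Hlu}.
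\end{example}

\begin{example}[Latt\`es maps]
For a Latt\`es map, $G$ acts on $Y=\C$, and each $F_x$ is a similarity of ratio $d^{-1/2}$. Hence $D_n=D_0$ for all $n$, and $\|g\|_n\geq c|g|-C_n$ with $c>0$ independent of $n$. By \eqref{eq:decay} there is no certificate. So the assumption on the orbifold in Theorem~\ref{thm:main} is needed.
\end{example}

\section{Existence of certificates}\label{sec:existence}

In this section, we prove the ``only if'' part of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:existence}
Every recursion of a postcritically-finite rational map $f$ with hyperbolic orbifold has a certificate.
\end{prop}

Let $\pi\colon\D\to\CDach\setminus P^\infty$ be the universal covering of the orbifold. It has local degree $\nu(\pi(z))$ at $z$. Fix $o\in\pi^{-1}(*)$ and identify $G$ with the deck group, so that the lift of $g$ starting at $o$ ends at $go$. The inverse of $f$ lifts to holomorphic maps $F_x\colon\D\to\D$ with $f\circ\pi\circ F_x=\pi$; see \cite[\S19]{Milnor}. We normalize them so that $F_x(o)$ is the endpoint of the lift of $\lambda_x$ starting at $o$. Then \eqref{eq:equiv} holds, since both sides are lifts of the inverse of $f$ and agree at $o$. For each $z\in\D$, the points $\pi(F_vz)$, $v\in X^n$, exhaust $f^{-n}(\pi(z))$.

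Let $u_0(z)=4(1-|z|^2)^{-2}$ be the hyperbolic area density. It descends to a finite measure $\mu$ on $\CDach$. Put
\[
u_n(z):=\sum_{v\in X^n}u_0(F_vz)\,|F_v'(z)|^2 .
\]
This is a $G$-invariant area density, and it descends to the measure $f^n_*\mu$.

\begin{claim1}
Every sequence of convex combinations of the $u_n$ has a locally uniformly convergent subsequence. Each limit either vanishes identically or has only isolated zeros.
\end{claim1}

\begin{proof}
We have $u_n(z)=K_n(z,z)$, where
\[
K_n(z,w)=\sum_{v\in X^n}\sum_{j\geq0}4(j+1)\,F_v(z)^jF_v'(z)\,\overline{F_v(w)^jF_v'(w)} .
\]
In particular, $u_n$ is subharmonic. All the measures $f^n_*\mu$ have the same mass, so the $u_n$ are locally bounded in $L^1$. By the sub-mean value property, they are locally uniformly bounded.

Any convex combination $K$ of the $K_n$ is holomorphic in $(z,\overline w)$ and satisfies
\[
|K(z,w)|^2\leq K(z,z)K(w,w).
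\]
Montel's theorem gives a convergent subsequence, whose limit $K$ has the same two properties. If $K(w,w)>0$ for some $w$, then each zero of $K(z,z)$ is a zero of the non-zero holomorphic function $K(\cdot,w)$.
\end{proof}

\subsection{Maps with a periodic critical point}
Suppose that $P^\infty\neq\emptyset$. Let $B$ be a closed disc in the Fatou set that is disjoint from $P^\infty$. Every orbit visits $B$ only finitely often, so $\mu(f^{-n}(B))\to0$ by dominated convergence. Thus every limit of the sequence $(u_n)$ vanishes on an open set. By Claim~1, $u_n\to0$ locally uniformly.

Choose small disjoint smooth open discs about the points of $P^\infty$ whose union $U$ satisfies $f(U)\subset U$. Let $Y=\pi^{-1}(\CDach\setminus U)$, with the path metric $D_0$ induced by the hyperbolic metric. Then $Y$ is connected, $G$ acts cocompactly on it, and $F_x(Y)\subset Y$. Minkowski's integral inequality, applied along paths in $Y$, gives
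\[
D_n\leq\sup_Y\,(u_n/u_0)^{1/2}\cdot D_0 .
\]
The supremum tends to $0$, and Lemma~\ref{lem:geometric} applies.

\subsection{Maps whose Julia set is the sphere}
Now suppose that $P^\infty=\emptyset$. Then $G$ acts cocompactly on $\D$, the Julia set is $\CDach$, and the iterated preimages of any point are dense.

Let $u$ be a limit of the averages $(u_0+\dots+u_{N-1})/N$. It is a continuous $G$-invariant density with the same mass as $u_0$ on a fundamental domain. So its zeros are isolated. Since $(u_N-u_0)/N\to0$, we have
\begin{equation}\label{eq:invariant}
\sum_{x\in X}u(F_xz)\,|F_x'(z)|^2=u(z).
\end{equation}
This is the well-known absolutely continuous invariant measure of $f$. We use it as a metric.

Let $D_0$ be the length metric on $Y=\D$ defined by $\sqrt{u(z)}\,|dz|$. As the zeros of $u$ are isolated, $D_0$ induces the usual topology. By cocompactness, it is proper and geodesic. Minkowski's integral inequality and \eqref{eq:invariant} give $D_1\leq D_0$. Hence, by \eqref{eq:Dsum},
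\[
D_0\geq D_1\geq D_2\geq\cdots .
\]
We call $\beta\colon\R\to\D$ a \emph{straight line} if $D_n(\beta(s),\beta(t))=|s-t|$ for all $n\geq0$ and $s,t\in\R$.

\begin{claim2}
There is no straight line.
\end{claim2}

\begin{proof}
Suppose that $\beta$ is a straight line. Fix $n$, and for $s<t$ consider the vector
\[
V(s,t)=\big(D_0(F_v\beta(s),F_v\beta(t))\big)_{v\in X^n},
\]
which has norm $t-s$. If $r<s<t$, then $V(r,t)\leq V(r,s)+V(s,t)$ in each coordinate, while the norms add up exactly. So equality holds in each coordinate, and the three vectors are proportional. It follows that there are constants $c_v$ with
\begin{equation}\label{eq:speed}
D_0(F_v\beta(s),F_v\beta(t))=c_v|s-t|\qquad\text{for all }s,t\in\R.
\end{equation}
Each $c_v$ is positive, because $F_v$ is a non-constant holomorphic map.

Next, let $a=\beta(s)$ and $b=\beta(t)$. By \eqref{eq:Dsum},
\[
\sum_{x}D_n(F_xa,F_xb)^2=D_{n+1}(a,b)^2=D_1(a,b)^2=\sum_xD_0(F_xa,F_xb)^2 .
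\]
Since $D_n\leq D_0$, the two sums agree term by term. Hence $t\mapsto F_x\beta(t/c_x)$ is again a straight line.

Let $\Sigma$ be the union of all straight lines. It is $G$-invariant, and it is closed by the Arzel\`a--Ascoli theorem. We have just seen that $F_x(\Sigma)\subset\Sigma$ for all $x$. So $\pi(\Sigma)$ is a non-empty closed set that contains its preimage under $f$. Thus $\Sigma=\D$.

Let $E\subset\CDach$ be the finite set consisting of $P$ and the projections of the zeros of $u$. Take any $p\in\CDach$, a point $z_0\in\pi^{-1}(p)$, and a straight line $\beta$ with $\beta(0)=z_0$. Let $y\notin E$ satisfy $f^n(y)=p$, and choose $v\in X^n$ with $\pi(F_vz_0)=y$. Then $F_v$ has local degree $m=\nu(p)/\deg(f^n,y)$ at $z_0$, and $u(F_vz_0)>0$. So \eqref{eq:speed} shows that $|\beta(t)-z_0|^m$ is comparable to $|t|$ as $t\to0$. This determines $m$ in terms of $\beta$ alone. We conclude that $\deg(f^n,y)$ is the same for all $n$ and all $y\in f^{-n}(p)\setminus E$.

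Every iterated preimage of $p$ has a further preimage outside $E$. So the common value is a multiple of all the local degrees that define $\nu(p)$, and hence it equals $\nu(p)$. Now let $y\in\CDach$ be arbitrary, and choose $z\notin E$ with $f^n(z)=y$. Then
\[
\nu(f(y))=\deg(f^{n+1},z)=\deg(f,y)\deg(f^n,z)=\deg(f,y)\,\nu(y).
\]
This is \eqref{eq:parabolic}, which is impossible for a hyperbolic orbifold.
\end{proof}

We deduce that there is $n\in\N$ such that
\begin{equation}\label{eq:gain}
D_n(a,b)\leq n-1/n\qquad\text{whenever }D_0(a,b)=n.
\end{equation}
Otherwise, for each $n$ there is a $D_0$-geodesic $\beta_n\colon[-n/2,n/2]\to\D$ whose endpoints violate \eqref{eq:gain}. The triangle inequality for $D_n$ and the monotonicity of the $D_m$ give
\[
|s-t|-1/n\leq D_m(\beta_n(s),\beta_n(t))\leq|s-t|\qquad\text{for all }m\leq n.
\]
After translating by $G$, the points $\beta_n(0)$ lie in a compact set. A subsequence then converges to a straight line, contrary to Claim~2.

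Cutting a geodesic into segments of length $n$, we obtain $D_n\leq(1-n^{-2})D_0+n$ from \eqref{eq:gain}. Lemma~\ref{lem:geometric} now provides a certificate. This completes the proof of Proposition~\ref{prop:existence}.

\section{Pullbacks of closed curves}\label{sec:curves}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:curves}]
By Proposition~\ref{prop:existence}, rationality implies the existence of a certificate. We show that a certificate implies \eqref{eq:curves}, and that \eqref{eq:curves} implies rationality.

Suppose there is a certificate, and let $\gamma$ represent $g\in G$. The pullbacks of $\gamma$ under $f^n$ correspond to the cycles of $g$ on $X^n$. If $v$ lies on the cycle of $\delta$, then this cycle has length $m=\deg\delta$, and $(g^m)_v$ represents $\delta$. Moreover, $(g^N)_v=((g^m)_v)^{N/m}$ when $m$ divides $N$. Letting $N\to\infty$ through common multiples of all cycle lengths, we find
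\[
\frac{\|g^N\|_n^2}{N^2}\longrightarrow\sum_\delta\deg\delta\cdot\frac{\ell(\delta)^2}{(\deg\delta)^2}.
\]
By \eqref{eq:decay}, the limit is at most $C^2\kappa^{2n}\ell(\gamma)^2$. This proves \eqref{eq:curves}.

Now assume \eqref{eq:curves}, and let $\Gamma$ be a multicurve. Each $\gamma\in\Gamma$ splits $G$ as an amalgam of two free products of cyclic groups. In each of them, $\gamma$ is a product of generators of at least two different factors. So $\gamma$ has infinite order in $G$, and $\ell(\gamma)>0$ because $G$ is word hyperbolic. Let $w\geq0$ be an eigenvector of $f_\Gamma$ for its spectral radius $r$, and put $\Phi(w)=\sum_\gamma w_\gamma\ell(\gamma)^2>0$. Degrees of pullbacks multiply under iteration. Hence \eqref{eq:curves} gives
\[
r^n\Phi(w)=\Phi(f_\Gamma^nw)\leq C\kappa^n\Phi(w)
\]
for all $n$, so that $r<1$. By Thurston's theorem, $f$ is equivalent to a rational map.
\end{proof}

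The group $\IMG(f)$ is the quotient of $G$ by the kernel of its action on $\bigcup_nX^n$. With lengths measured in this quotient, its contraction coefficient is
\[
\eta_p=\lim_{n\to\infty}\Big(\limsup_{|g|\to\infty}\frac1{|g|}\Big(\sum_{v\in X^n}|g_v|^p\Big)^{1/p}\Big)^{1/n}.
\]

\begin{proof}[Proof of Corollary \ref{cor:img}]
A certificate $(n,L)$ consists of finitely many strict inequalities. They remain true when the $\ell^2$-norm is replaced by the $\ell^p$-norm for some $p\in(1,2)$. The proof of Lemma~\ref{lem:iterate} then gives $\theta<1$ such that the $\ell^p$-norm of the section lengths at level $jn$ is at most $\theta^j|g|+C_j$. Every element of $\IMG(f)$ has a preimage of the same length in $G$, and projection does not lengthen sections. So the same bound holds in $\IMG(f)$, and $\eta_p<1$.

The limit space of $\IMG(f)$ is homeomorphic to the Julia set \cite[\S6.4]{Nek05}. If this is $\CDach$, then its conformal dimension is at least $2$, and $\theta_p\geq1$ by the theorem of \cite{Nek26} quoted in the introduction.
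\end{proof}

\section{Combinatorial classification}\label{sec:classification}

\subsection{From recursions to maps}
Let $\Pi=\langle s_1,\dots,s_k\mid s_1\cdots s_k=1\rangle$. Consider a table that assigns to each $s_i$ a permutation of $X$ and sections $(s_i)_x\in\Pi$. Suppose it has the following properties.
\begin{enumerate}[label=(R\arabic*)]
\item The rule \eqref{eq:cocycle} respects the relation of $\Pi$, and $\Pi$ acts transitively on $X$.
\item The permutations $s_1,\dots,s_k$ have $kd-2d+2$ cycles in total.
\item If $x$ lies on a cycle of $s_j$ of length $m$, then $(s_j^m)_x$ is trivial or has the form $cs_ic^{-1}$. Each index $i$ arises in this way from exactly one cycle.
\end{enumerate}
These tables are exactly the recursions of the orientation-preserving branched coverings $f$ of $S^2$ with $f(P)\subset P$ and all critical values in $P$; see \cite[\S2]{BD2} and \cite{Kam}. The cycles of $s_j$ correspond to the preimages of $p_j$, and their lengths are the local degrees. So the weights $\nu_i$ can be read off the table. We call the table a \emph{sphere recursion} if, in addition, the following holds.
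\begin{enumerate}[label=(R4)]
\item All $\nu_i$ are at least $2$, and $\sum_i(1-1/\nu_i)>2$.
\end{enumerate}
From now on sections are taken in $G$. The \emph{size} of the recursion is the least $M\geq2$ such that all $|(s_i)_x|\leq M$ and all conjugators $c$ in (R3) can be chosen with $|c|\leq M$.

Let $\psi$ and $\psi'$ be sphere recursions of maps $f$ and $f'$, with groups $G$ and $G'$. Consider an isomorphism $\alpha\colon G\to G'$ induced by an orientation-preserving homeomorphism of the orbifolds. It has the form $\alpha(s_i)=t_is'_{\sigma(i)}t_i^{-1}$ for a permutation $\sigma$. Its \emph{length} is the least possible value of $\max_i|t_i|$. We say that $\alpha$ is a \emph{substitution carrying $\psi$ to $\psi'$} if there are a bijection $x\mapsto x'$ of $X$ and elements $b_x\in G'$ with
\begin{equation}\label{eq:subst}
(x^g)'=(x')^{\alpha(g)},\qquad \alpha(g)_{x'}=b_x^{-1}\,\alpha(g_x)\,b_{x^g}\qquad\text{for all }g\in G,\ x\in X.
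\end{equation}
Two properties follow directly from \eqref{eq:cocycle}. First, \eqref{eq:subst} extends to all levels $X^n$, by the inductive rules $(xv)'=x'(v')^{b_x}$ and $b_{xv}=b_v(b_x)_{v'}$. Second, $g\mapsto h^{-1}\alpha(g)h$ is again a substitution for every $h\in G'$. For it, one replaces $x'$ by $(x')^h$ and $b_x$ by $h^{-1}b_xh_{x'}$.

We use the Dehn--Nielsen--Baer theorem for hyperbolic orbifolds \cite{MH}. It says that an isomorphism $G\to G'$ taking each $s_i$ to a conjugate of some $s_j'$ is induced by a homeomorphism of the orbifolds. It also says that an orientation-preserving homeomorphism that fixes $P$ pointwise and induces an inner automorphism of $G$ is isotopic to the identity relative to $P$. The next lemma is known \cite{Kam,Nek05,BD2}. We recall the proof because we work in $G$ rather than in $\Pi$.

\begin{lemma}\label{lem:subst}
The maps $f$ and $f'$ are equivalent if and only if a substitution carries $\psi$ to $\psi'$.
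\end{lemma}

\begin{proof}
An equivalence induces a substitution, with the $b_x$ recording the change of connecting paths. Conversely, suppose that a substitution exists. After conjugating $f'$ and changing its connecting paths, we may assume that $\psi=\psi'$ over $G$. The two coverings have the same monodromy, so $f=f'\circ\varphi$ for an orientation-preserving homeomorphism $\varphi$ that matches the labels of the preimages of $*$.

The $s_i$ are non-trivial and pairwise non-conjugate in $G$. So (R3) assigns the same cycle to $p_i$ for both maps, and $\varphi$ fixes $P$ pointwise. If $x^g=x$, then $\varphi$ takes the lift of $g$ at $x$ under $f$ to its lift under $f'$, and both lifts give the section $g_x$. For fixed $x$, these sections exhaust $G$. Thus $\varphi$ induces an inner automorphism and is isotopic to the identity relative to $P$.
\end{proof}

Whether a given assignment $s_i\mapsto t_is'_{\sigma(i)}t_i^{-1}$ is a substitution is decided by standard algorithms for Fuchsian groups. These groups are Hopfian and have solvable word and membership problems \cite{Scott}, so one can test whether it is an isomorphism. Its orientation is found by enumerating mapping classes until one induces it. Finally, for each bijection $x\mapsto x'$, solving \eqref{eq:subst} is a simultaneous conjugacy problem for the sections of finitely many generators of a point stabilizer; see \cite{BH}.

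\subsection{From maps to flows}
Fix $n\in\N$ and $v\in X^n$. A \emph{route} from $v$ consists of a formal product $a=s_{j_1}^{m_1}\cdots s_{j_r}^{m_r}$ and an index $j$. Its \emph{length} is $\sum_l|m_l|$. Put $v_0=v$, and let $v_l$ be the image of $v_{l-1}$ under $s_{j_l}^{m_l}$. The route \emph{uses} the pairs
\[
(v_{l-1},j_l),\ (v_l,j_l)\quad(l=1,\dots,r)\qquad\text{and}\qquad(v_r,j),
\]
counted with multiplicity. Its \emph{value} is the section $(as_j^ma^{-1})_v\in G$, where $m$ is the length of the cycle of $s_j$ through $v_r$. The pairs $(w,j)\in X^n\times\{1,\dots,k\}$ are the edges of the preimage of the star under $f^n$. A route is a path in this planar graph that may wind freely around the vertices lying over $P$.

\begin{definition*}
A \emph{flow} of level $n$ consists of $v\in X^n$, $c\in G$, and, for each $i$, a non-empty finite list of routes from $v$ with value $c^{-1}s_ic$. Let $U_i(e)$ be the average number of times that a route in the $i$-th list uses the pair $e$. The \emph{energy} of the flow is $\max_i\sum_eU_i(e)^2$.

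A \emph{full certificate} consists of a power of two $n\geq k$, called its \emph{level}, a flow of level $n$ with energy at most $n^2$, and a number $L\in\N$ such that
\begin{equation}\label{eq:full}
\|g\|_n\leq L/n^2\qquad\text{whenever }|g|\leq L.
\end{equation}
Its \emph{height} is the maximum of $d$, $L$, the size of the recursion, and the lengths of the routes.
\end{definition*}

The energy is a discrete extremal length. The next proposition is a length--area estimate, and it reflects the logarithmic growth of resistance in the plane.

\begin{prop}\label{prop:flow}
Every recursion of a postcritically-finite rational map $f$ with hyperbolic orbifold has flows of level $n$ and energy at most $Cn$ for all large $n$.
\end{prop}

\begin{proof}
We use the spherical metric. After an isotopy, we may assume that the star is smooth and that no iterate of $f$ maps $*$ into $P$. Choose a second smooth star with the same endpoints $p_j$, otherwise disjoint from the first. We call its arcs \emph{cuts}. The loop $s_j$ crosses the $j$-th cut once and misses the others.

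The complement of the cuts is a disc. For $z\notin P$, let $\xi(z)$ be a path in this disc from $z$ to $*$. If $z$ lies on the cuts, we fix a side from which the path leaves. Choose small disjoint discs $B_j$ about the $p_j$, each meeting the cuts in a single arc. There is $\varepsilon>0$ such that $B_j$ contains the closed $\varepsilon$-ball about $p_j$ and the following holds. If a path of length at most $\varepsilon$ in $\CDach\setminus P$ is closed up by the paths $\xi$, then the resulting loop is a power of some $s_j$ or a word of length at most $k$. Indeed, the path lies either in some $B_j$ or in a small disc disjoint from $P$.

For $z\notin f^{-n}(P)$, let $v(z)\in X^n$ be the endpoint of the lift of $\xi(f^n(z))$ that starts at $z$. The sets $W_w=\{z:v(z)=w\}$ are disjoint, and $f^n$ maps each of them bijectively onto $\CDach\setminus P$. With $\rho$ the spherical norm of the derivative of $f^n$, this gives
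\begin{equation}\label{eq:area}
\int_{W_w}\rho^2\,dA=4\pi .
\end{equation}

Fix $i$. Embed the square $\{|x|+|y|\leq1\}$ by a bi-Lipschitz map that takes its horizontal diagonal to $e_i$ and whose image meets $P$ only in $p_i$. Let $\beta$ be the image of the broken line through $(-1,0)$, $(0,\tau)$, $(1,0)$, where $\tau$ is uniformly distributed in $[-1,1]$. This is a random arc from $*$ to $p_i$ that is isotopic to $e_i$. Almost surely it meets $f^{-n}(P)$ only in $p_i$. If $\Delta(z)$ is the distance from $z$ to $\{*,p_i\}$, then for every Borel function $\phi\geq0$ we have
\begin{equation}\label{eq:fan}
\mathbb E\int_\beta\phi\,ds\leq C\int_{\CDach}\frac{\phi}{\Delta}\,dA .
\end{equation}

Let $\Lambda>1$ be a Lipschitz constant for $f$. Remove from $\beta$ its initial and final subarcs of length $r=\varepsilon\Lambda^{-n}$. On the remaining middle part we have $\Delta\geq r/C$. We choose the following \emph{division points} on $\beta$: the point $*$, the two ends of the middle part, and points of the middle part spaced at $\rho$-length $\varepsilon$, with a uniformly random offset. Each resulting piece of $\beta$ has an image under $f^n$ of length at most $\varepsilon$.

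Every piece except the last gives a power of a generator or a word of length at most $k$. Let $a$ be the product of these, and let $j$ be defined by $f^n(p_i)=p_j$. Then $(a,j)$ is a route from $v=v(*)$, which passes through $v(z)$ for each division point $z$. The last piece lies in the component of $f^{-n}(B_j)$ containing $p_i$, and this component contains no other point of $f^{-n}(P)$. Hence the lift of $as_j^ma^{-1}$ at $v$ is homotopic in $\CDach\setminus P$ to the loop that runs back along the lift of $\xi(f^n(*))$ to $*$, follows $\beta$, turns once around $p_i$, and returns. So the value of the route is $c^{-1}s_ic$, where $c$ depends neither on $i$ nor on the random choices.

Let $N(w)$ be the expected number of division points in $W_w$. The three special points contribute a vector of $\ell^1$-norm $3$ to $N$. By \eqref{eq:fan}, \eqref{eq:area}, and the Cauchy--Schwarz inequality, the others contribute at most
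\[
\frac C\varepsilon\int_{W_w\cap\{\Delta\geq r/C\}}\frac\rho\Delta\,dA\leq C\Big(\int_{W_w\cap\{\Delta\geq r/C\}}\frac{dA}{\Delta^2}\Big)^{1/2}
\]
to $N(w)$. Therefore
\[
\sum_wN(w)^2\leq C+C\int_{\{\Delta\geq r/C\}}\frac{dA}{\Delta^2}\leq Cn .
\]
Each piece accounts for at most $2k$ uses. If it uses a pair $(w,j)$, then $w$ is reached from $v(z)$ by a word of length at most $k$, for an endpoint $z$ of the piece. Only boundedly many elements of $X^n$ are related to a given one in this way. So the expected numbers of uses have square sum at most $Cn$.

The random route takes countably many values. We condition on a finite set of values of probability at least $1/2$ and approximate the probabilities by rational numbers. This gives a finite list, and it changes the bound only by a constant factor.
\end{proof}

\subsection{Bounding the substitutions}
The next lemma plays the flow of one recursion against the contraction of the other.

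\begin{lemma}\label{lem:bound}
Suppose that $\psi$ has a flow of level $n$ and energy at most $R$, with routes of length at most $Q$. Suppose that $\psi'$ has size $M$ and satisfies $\|g\|_n\leq\theta|g|+A$ for all $g\in G'$. If some substitution carries $\psi$ to $\psi'$, then the least length $K$ of such a substitution satisfies
\[
K\leq\sqrt{kR}\,(\theta K+A)+(Q+2)M^n .
\]
\end{lemma}

\begin{proof}
We begin with two facts about $\psi'$. First, $|g_y|\leq M^n|g|$ for $y\in X^n$. Second, if $y\in X^n$ lies on a cycle of a generator $s'$ of length $m$, then $(s'^{\,m})_y$ is trivial or is conjugate to a generator by an element of length at most $M+\dots+M^n\leq2M^n$. This follows from (R3) by induction, since the section at level $n-1$ of a conjugator from (R3) has length at most $M^n$.

Let $\alpha(s_j)=t_js'_{\sigma(j)}t_j^{-1}$ be a substitution with all $|t_j|\leq K$. We use \eqref{eq:subst} at level $n$. Give the pair $(w,j)$ the weight $\omega(w,j)=|(t_j)_{w'}|$. Then
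\[
\sum_e\omega(e)^2=\sum_j\|t_j\|_n^2\leq k(\theta K+A)^2 .
\]
Fix $i$. The average total weight of the pairs used by a route in the $i$-th list is $\sum_eU_i(e)\omega(e)$. By the Cauchy--Schwarz inequality, some route $(a,j)$ in this list has total weight at most $\sqrt{kR}\,(\theta K+A)$.

For the $l$-th factor of $a$, equation \eqref{eq:cocycle} gives
\[
\alpha(s_{j_l}^{m_l})_{v'_{l-1}}=(t_{j_l})_{v'_{l-1}}\cdot q_l\cdot\big((t_{j_l})_{v'_l}\big)^{-1},
\]
where $q_l$ is a section of the $m_l$-th power of a generator. So $|q_l|\leq|m_l|M^n$. Multiplying these expressions and $(t_j)_{v_r'}$, we see that $q:=(\alpha(a)t_j)_{v'}$ satisfies
\[
|q|\leq\sqrt{kR}\,(\theta K+A)+QM^n .
\]

Put $g=as_j^ma^{-1}$, so that $v^g=v$ and $g_v=c^{-1}s_ic$. We compute $\alpha(g)_{v'}$ in two ways. By \eqref{eq:subst}, it equals $h^{-1}\alpha(s_i)h$, where $h=\alpha(c)b_v$ does not depend on $i$. By \eqref{eq:cocycle}, it equals
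\[
q\,\big((s'_{\sigma(j)})^m\big)_y\,q^{-1},
\]
where $y$ is the image of $v'$ under $\alpha(a)t_j$ and lies on a cycle of $s'_{\sigma(j)}$ of length $m$. The middle factor is conjugate to $s'_{\sigma(i)}$. By the second fact above, the conjugator can be chosen of length at most $2M^n$.

Thus the substitution $g\mapsto h^{-1}\alpha(g)h$ has length at most $\sqrt{kR}\,(\theta K+A)+(Q+2)M^n$. The lemma follows from the minimality of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
If $\psi$ has a full certificate, then $(n,L)$ is a certificate. So $\psi$ is a recursion of a rational map by Theorem~\ref{thm:main}. Conversely, let $\psi$ be a recursion of a rational map, and let $n$ be a large power of two. Proposition~\ref{prop:flow} gives a flow of energy at most $n^2$. By \eqref{eq:decay}, inequality \eqref{eq:full} holds for large $L$.

Now let $\psi$ and $\psi'$ have full certificates of levels $n\geq n'$ and heights at most $H$. Note that $n'\geq4$, because $k\geq3$. If a substitution carries $\psi$ to $\psi'$, then the rational maps are conformally conjugate, by Lemma~\ref{lem:subst} and Thurston's theorem.

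Conversely, suppose that they are conjugate, so that a substitution exists. Apply \eqref{eq:iterate} to $\psi'$ with $\theta=(n')^{-2}$ and $j=n/n'$. Since $(n')^j\geq jn'=n$, we get
\[
\|g\|_n\leq n^{-2}|g|+H^{n/2+1}\qquad\text{for all }g\in G'.
\]
Lemma~\ref{lem:bound}, with $R=n^2$, gives
\[
K\leq\frac{\sqrt k}{n}\,K+n\sqrt k\,H^{n/2+1}+(H+2)H^n .
\]
We have $\sqrt k/n\leq1/2$, because $n\geq k$ and $n\geq4$. As $H\geq2$, it follows that
\[
K\leq2n^2H^{n/2+1}+4H^{n+1}\leq H^{3n}.
\]

Finally, send each fully certified sphere recursion to the conjugacy class of its rational map. The first part of the proof shows that this map is well defined and surjective. The second part shows that its fibers are the classes in the statement.
\end{proof}

\end{document}
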